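\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\mon}{\mathsf e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wt}{\mathrm{wt}}

\title{On Sparse Parity-Check Codes Beyond the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
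\maketitle

\begin{abstract}
We prove that certain algebraic geometry codes of length $n$ on Drinfeld modular curves can be lengthened by $o(n)$ coordinates so that they acquire a parity-check matrix with $n^{o(1)}$ nonzero entries in every row and column.

It follows that sparse codes attain the Tsfasman--Vl\u{a}du\c{t}--Zink bound over every field of square order, and the bound of Bassa, Beelen, Garcia and Stichtenoth over the other non-prime fields. In particular, they exceed the Gilbert--Varshamov bound, in an interval of relative distances, over every non-prime field with $q\ge 49$ elements, $q\neq125$.
\end{abstract}

\section{Introduction}

This paper asks how much rate a code must give up in order to have sparse parity checks.

A linear code of length $n$ and rate $R$ over $\F_q$ is a subspace of $\F_q^n$ of dimension $Rn$. Its relative distance is the least fraction of nonzero coordinates in a nonzero codeword. Let $R_q(\delta)$ be the supremum of the rates of infinite families of linear codes with relative distance at least $\delta$. Random codes give the Gilbert--Varshamov (GV) bound
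\[
R_q(\delta)\ \ge\ 1-H_q(\delta),\qquad 0<\delta<1-1/q,
\]
where $H_q$ is the $q$-ary entropy function.

We call a matrix \emph{$w$-sparse} if each of its rows and columns has at most $w$ nonzero entries, and a code $w$-sparse if it is the kernel of such a matrix. For bounded $w$ these are Gallager's Low-Density Parity-Check (LDPC) codes \cite{Gal}. Given a function $w=w(n)$, define $R_{q,w}(\delta)$ in the same way as $R_q(\delta)$, using only $w(n)$-sparse codes.

Random LDPC codes approach the GV bound as $w$ grows, over every finite field \cite{Gal,MRRSW}. In the opposite direction, Burshtein et al.\ \cite{BKLM} and Ben-Haim and Litsyn \cite{BL} showed that for binary codes and fixed $w$ the general upper bounds on the rate can be lowered. Iceland and Samorodnitsky \cite{IS} lowered them further by estimating balls in coset leader graphs, following Friedman and Tillich \cite{FT}. The latest bounds of this kind are in \cite{SY,AG}. Their gain over the general bounds disappears as $w$ grows.

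This leaves a basic question. Is the GV bound the limit for sparse codes, or can they be as good as the best linear codes? For binary codes the two alternatives may coincide. Over larger fields they do not, by the following result.

\begin{theorem}[\cite{TVZ,Iha,BBGS}]\label{thm:known}
Let $q=s^r$, where $s$ is a prime power and $r=j+k$ with $j,k$ coprime positive integers. Set
\[
\gamma=\frac12\left(\frac1{s^j-1}+\frac1{s^k-1}\right).
\]
Then $R_q(\delta)\ge 1-\delta-\gamma$.
\end{theorem}

For $j=k=1$ we have $\gamma=1/(\sqrt q-1)$, and this is the Tsfasman--Vl\u{a}du\c{t}--Zink (TVZ) bound. The codes behind Theorem~\ref{thm:known} are algebraic geometry (AG) codes, and they are as far from sparse as possible: once the rate exceeds $\gamma$ by a constant, \emph{every} nonzero parity check has weight $\Omega(n)$.

Our main technical result is that a few extra coordinates change this. A code $\widetilde C\subseteq\F_q^{n+h}$ is a \emph{lengthening} of $C\subseteq\F_q^n$ by $h$ if deleting the last $h$ coordinates maps $\widetilde C$ bijectively onto $C$. Lengthening preserves the dimension and does not decrease the minimal distance.

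\begin{theorem}\label{thm:main}
Let $q$ and $\gamma$ be as in Theorem~\ref{thm:known}, and let $0<R<1-\gamma$. For infinitely many $n$ there is a linear subcode $C\subseteq\F_q^n$ of an AG code, of rate at least $R$ and relative distance at least $1-\gamma-R-o(1)$, which has a $w$-sparse lengthening by $O(n/\sqrt{\log n})$ coordinates, where
\begin{equation}\label{eq:w}
w=\exp\Big(O\big((\log n)^{3/4}(\log\log n)^{1/4}\big)\Big).
\end{equation}
\end{theorem}

The added coordinates do not affect the asymptotic parameters, so we obtain our main result.

\begin{corollary}\label{cor:main}
Let $q$ and $\gamma$ be as in Theorem~\ref{thm:known}. For a function $w(n)=n^{o(1)}$ of the form~\eqref{eq:w},
\[
R_{q,w}(\delta)\ \ge\ 1-\delta-\gamma\qquad\mbox{for all } 0<\delta<1-\gamma .
\]
In particular, if $q\ge49$ is neither a prime nor $125$, then $R_{q,w}(\delta)>1-H_q(\delta)$ on a nonempty interval of values of $\delta$.
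\end{corollary}

A simpler construction gives sparser checks at some cost in rate. Let $A(s)$ be Ihara's constant, the upper limit of the ratio between the number of rational points and the genus for curves over $\F_s$. It is positive, and $A(s)=\sqrt s-1$ when $s$ is a square.

\begin{theorem}\label{thm:kummer}
Let $q=s^r$ with $r\ge2$. For a function $w(n)=\exp\big(O(\sqrt{\log n}\,(\log\log n)^{3/2})\big)$,
\[
R_{q,w}(\delta)\ \ge\ 1-\delta-\frac1{A(s)}\qquad\mbox{for all } 0<\delta<1-\frac1{A(s)} .
\]
\end{theorem}

\begin{remark}
The weight $w$ in these statements is subpolynomial but not bounded, and the field is not prime. We do not decide whether codes with bounded $w$ can exceed the GV bound, and we prove nothing new about binary codes.
\end{remark}

\subsubsection*{Comparing with Known Bounds}
To our knowledge, the GV bound was the best lower bound on $R_{q,w}(\delta)$ for every fixed $q$ and every $w(n)=n^{o(1)}$. Corollary~\ref{cor:main} replaces it, where this is an improvement, by the bound of Theorem~\ref{thm:known} for unrestricted linear codes.

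The proofs use ideas from the study of matrix rigidity. Cutting a circuit at a few gates is due to Valiant \cite{Val}. Lemma~\ref{lem:kron} is a circuit form of the non-rigidity of Kronecker products, found by Alman and Williams \cite{AW} and Alman \cite{Alm}. The concentration of degrees in the group algebra of a $p$-group goes back to Croot, Lev and Pach \cite{CLP}. It was applied to rigidity by Dvir and Edelman \cite{DE}, and to nonabelian groups by Sawin \cite{Saw}. Riemann--Roch spaces were studied as modules over a group algebra by Nakajima \cite{Nak}. Couveignes and Gasnier \cite{CG} used this structure for fast encoding, and Narayanan and Weidner \cite{NW} used products of functions from smaller curves for the same purpose. Our curves are models of the Drinfeld modular curves of \cite{BBGS,Gek}.

The new step is to describe an AG code by a linear system over the group algebra of a \emph{product} of small $p$-groups, and then to eliminate almost all of its unknowns without losing sparsity.

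\subsubsection*{Organization}
Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:kummer} in Section~\ref{sec:kummer}. Section~\ref{sec:compare} compares the results with other bounds.

\subsubsection*{Notation}
The characteristic of $\F_q$ is $p$. Implied constants depend only on $q$. We write $g_X$ for the genus of a curve $X$ and $\cL(D)$ for the Riemann--Roch space of a divisor $D$. Standard facts on function fields and ramification are taken from \cite{Sti,Ser}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The first two subsections are linear algebra: they show that a certain kind of linear system defines a code with a short sparse lengthening. The last two construct an AG code defined by such a system.

\subsection{Maps with Few Auxiliary Variables}

Call a linear map between coordinate spaces over $\F_q$ a \emph{$(w,h)$-map} if, for some $h'\le h$, there are auxiliary linear forms $\xi_1,\dots,\xi_{h'}$ in the input with the following properties. Each $\xi_i$ is written as a linear combination of the input coordinates and $\xi_1,\dots,\xi_{i-1}$. Each output coordinate is written as a linear combination of the input coordinates and the auxiliary forms. The matrix of coefficients of all these combinations is $w$-sparse. We use three rules.
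\begin{itemize}
\item The direct sum of a $(w,h_1)$-map and a $(w,h_2)$-map is a $(w,h_1+h_2)$-map.
\item The composition of a $(w_1,h_1)$-map and a $(w_2,h_2)$-map is a $(w_1w_2,h_1+h_2)$-map. To see this, substitute the expressions for the outputs of the first map into the second.
\item The kernel of a $(w,h)$-map has a $(w+1)$-sparse lengthening by at most $h$. Append the values of the $\xi_i$. The checks are the equations defining the $\xi_i$ and the vanishing of the outputs.
\end{itemize}

\begin{lemma}\label{lem:kron}
Let $B_1,\dots,B_M$ be $\ell\times\ell$ matrices, all lower triangular or all upper triangular. Let $0<\epsilon<1$ and $W_0=\ell\sqrt{M\ln(2/\epsilon)}$. Then $B_1\otimes\dots\otimes B_M$ is a $\big((\ell M)^{2W_0+3},\ \epsilon M\ell^M\big)$-map.
\end{lemma}

\begin{proof}
Index the coordinates by $a\in\{0,\dots,\ell-1\}^M$. Call $a$ typical if $\sum a_i$ is within $W_0$ of $(\ell-1)M/2$. By Hoeffding's inequality, at most $\epsilon\ell^M$ indices are atypical.

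Let $x^{(0)}$ be the input, and let $x^{(i)}$ be the result of applying $B_i$ to $x^{(i-1)}$ along the $i$-th index. The output is $x^{(M)}$. As auxiliary forms take the $x^{(i)}_a$ with $0<i<M$ and $a$ atypical, in increasing order of $i$.

Express an auxiliary form or an output through the previous stage, and keep expanding every term that is neither an input nor an auxiliary form. Each step preserves the index or changes one of its entries. By triangularity, all changes move $\sum a_i$ in the same direction. All indices met on the way, except the first and the last, are typical. Hence there are at most $2W_0+2$ changes.

So a nonzero coefficient joins two indices at Hamming distance at most $2W_0+2$. A ball of this radius has at most $(\ell M)^{2W_0+2}$ points, and there are $M$ stages.
\end{proof}

\subsection{Linear Systems over the Group Algebra of a $p$-Group}\label{sec:pgroup}

Let $G$ be a nontrivial finite $p$-group with a chain of normal subgroups $G=G^{(1)}\supseteq G^{(2)}\supseteq\cdots$, where $G^{(c)}=1$ for $c\ge m$. Assume that
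\begin{equation}\label{eq:series}
[G^{(c)},G^{(c')}]\subseteq G^{(c+c')},\qquad (G^{(c)})^p\subseteq G^{(pc)},\qquad |G^{(c)}/G^{(c+1)}|\le p^\nu .
\end{equation}
The quotients $G^{(c)}/G^{(c+1)}$ are vector spaces over $\F_p$. Lift their bases to elements $\tau_1,\dots,\tau_M$ of $G$, of depths $d_1\le\dots\le d_M<m$. Here $M\le\nu m$. Every element of $G$ is uniquely of the form $\tau^a=\tau_1^{a_1}\cdots\tau_M^{a_M}$ with $0\le a_i<p$.

Let $\Lambda=\F_q[G]$. We identify it with $\F_q^{|G|}$ using the basis $G$, and the \emph{support} of an element refers to this basis. Define monomials and their weights by
\[
\mon_a=(\tau_1-1)^{a_1}\cdots(\tau_M-1)^{a_M},\qquad \wt(a)=\sum_i a_id_i .
\]
The matrix expressing the $\mon_a$ through the $\tau^a$ is the $M$-th Kronecker power of a unitriangular $p\times p$ matrix. So the monomials form a basis, and Lemma~\ref{lem:kron} applies to the change of basis in both directions.

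Let $J_c$ be the span of the monomials of weight at least $c$. Then $J_1$ is the augmentation ideal, and $J_c=0$ for $c>pmM$. The first part of the next lemma is the theorem of Jennings \cite{Jen}, in the form valid for any chain satisfying~\eqref{eq:series}. We recall its proof.

\begin{lemma}\label{lem:jennings}
\begin{enumerate}
\item $J_cJ_{c'}\subseteq J_{c+c'}$.
\item For an integer $W\ge1$, every element of $\Lambda$ is congruent modulo $J_{2W+1}$ to an element whose support has size at most $\exp(4\sqrt{\nu W})$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $E_c$ be the span of all products $(x_1-1)\cdots(x_l-1)$ with $x_i\in G^{(c_i)}$ and $\sum c_i\ge c$. Then $E_cE_{c'}\subseteq E_{c+c'}$ and $J_c\subseteq E_c$. Also $E_c=0$ for large $c$, since the augmentation ideal is nilpotent. Consider the graded algebra $\bigoplus E_c/E_{c+1}$ and the identities
\[
xy-1=(x-1)+(y-1)+(x-1)(y-1),\quad xy-yx=yx(x^{-1}y^{-1}xy-1),\quad (x-1)^p=x^p-1 .
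\]
By the first, the classes of the $\tau_i-1$ generate this algebra. By the other two and~\eqref{eq:series}, commutators and $p$-th powers of generators are linear combinations of generators. So every product of generators can be reordered into a combination of monomials $\mon_a$, by induction on its length and its number of inversions. Thus $E_c\subseteq J_c+E_{c+1}$, and $E_c=J_c$ by descending induction.

2. Delete the monomials of weight greater than $2W$. Since $\mon_a$ involves only the $\tau^{a'}$ with $a'\le a$, the rest is supported on $\{\tau^a:\wt(a)\le2W\}$. Each depth occurs at most $\nu$ times, so for every $\lambda>0$ the size of this set is at most
\[
e^{2W\lambda}\prod_{d\ge1}(1-e^{-\lambda d})^{-\nu}\ \le\ \exp\Big(2W\lambda+\frac{\pi^2\nu}{6\lambda}\Big)\ \le\ \exp\Big(2W\lambda+\frac{2\nu}{\lambda}\Big).
\]
Take $\lambda=\sqrt{\nu/W}$.
\end{proof}

For a matrix $A$ over $\Lambda$, let $\overline A$ be its reduction modulo $J_1$, a matrix over $\F_q$. Vectors over $\Lambda$ are rows.

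\begin{proposition}\label{prop:elim}
Let $A$ and $B$ be matrices over $\Lambda$ of sizes $U\times E$ and $N\times E$, whose entries have supports of size at most $w_0$. Assume that $\overline A$ has rank $U$. Let
\[
C=\{x\in\Lambda^N:\ zA=xB\mbox{ for some }z\in\Lambda^U\}\ \subseteq\ \F_q^{N|G|}.
\]
Let $0<\epsilon<1/2$ and $W=\lceil pm\sqrt{M\ln(2/\epsilon)}\,\rceil$. Then $C$ has a $w$-sparse lengthening by at most $5\epsilon MU|G|$ coordinates, where
\[
\log w=O\Big(\log\big(w_0(U+E+N)\big)+\sqrt{\nu W}+\sqrt{M\log(1/\epsilon)}\,\log (2M)\Big).
\]
\end{proposition}

\begin{proof}
Let $A_0$ be a right inverse of $\overline A$ over $\F_q$. Then $AA_0$ is the identity plus a nilpotent matrix, so $A$ has a right inverse over $\Lambda$. In particular, $x\in C$ determines $z$. Applying the second part of Lemma~\ref{lem:jennings} to the entries of this inverse, we get a matrix $A'$ whose entries have supports of size at most $\exp(4\sqrt{\nu W})$ and such that
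\begin{equation}\label{eq:approx}
AA'\equiv 1\pmod{J_{2W+1}}.
\end{equation}

Let $\mu$ be the average weight of a monomial. Call a monomial \emph{low}, \emph{middle} or \emph{high} according as its weight is below, in, or above the interval $[\mu-W,\mu+W]$. By Hoeffding's inequality, all but $\epsilon|G|$ monomials are middle. Split each $z\in\Lambda^U$ accordingly, as $z=z_-+z_0+z_+$.

The key point is that the middle part of a solution can be recovered from $x$ and the low part. Indeed, if $zA=xB$, then
\[
(xB-z_-A)A'=(z_0+z_+)AA' .
\]
The vector $z_0+z_+$ involves only weights at least $\mu-W$. By~\eqref{eq:approx} and the first part of Lemma~\ref{lem:jennings}, the right-hand side differs from $z_0+z_+$ only in weights greater than $\mu+W$. Hence
\begin{equation}\label{eq:middle}
z_0=\mbox{the middle part of }(xB-z_-A)A' .
\end{equation}

Now define a linear map $\Psi$. Its input is $x\in\Lambda^N$ together with a vector $\zeta$ of length at most $\epsilon U|G|$, which lists the monomial coefficients of a low vector $z_-$ and a high vector $z_+$. The map proceeds as follows, carrying along whatever is needed later.
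\begin{enumerate}
\item Convert $z_-$ and $z_+$ to the basis $G$.
\item Compute $(xB-z_-A)A'$.
\item Convert the result to the monomial basis, keep its middle part, and convert back. Call this $z_0$.
\item Output $(z_-+z_0+z_+)A-xB$.
\end{enumerate}
If $\Psi(x,\zeta)=0$, then $x\in C$, and $\zeta$ consists of the low and high coefficients of the unique solution $z$. Conversely, by~\eqref{eq:middle}, every $x\in C$ arises in this way. So $\ker\Psi$ is a lengthening of $C$.

Multiplication by a matrix over $\Lambda$ with at most $K$ rows and columns, and with supports of size at most $v$, is given by a $Kv$-sparse matrix over $\F_q$. Therefore $\Psi$ is a composition of boundedly many maps, each of which is either a sparse matrix or a direct sum of identity maps and changes of basis. There are $4U$ changes of basis in all. By Lemma~\ref{lem:kron} and the first two rules, $\Psi$ is a $(w-1,\,4\epsilon MU|G|)$-map with $w$ as stated. The third rule finishes the proof.
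\end{proof}

\subsection{The Curves}

We need good curves with a Galois group that is a direct product. They are obtained from the torsion of Drinfeld modules of rank $r$, as in \cite{BBGS,Gek}. We twist the usual equation so that a whole fiber is rational, and we prove the required properties directly.

For a polynomial $\fn\in\F_s[T]$, write $|\fn|=s^{\deg\fn}$.

\begin{proposition}\label{prop:curves}
Let $\fn\in\F_s[T]$ be nonconstant and prime to $T$, and let $\cS=\F_s[T]/(\fn)$. There is a Galois extension $L$ of the rational function field $\F_q(u)$, with group $H\subseteq\GL_r(\cS)$, having the following properties. For a nonconstant divisor $\fd$ of $\fn$, let $H(\fd)=\{\tau\in H:\tau\equiv1\bmod\fd\}$, and let $L_\fd$ be its fixed field.
\begin{enumerate}
\item Only the place $u=\infty$ ramifies in $L$, and the place $u=0$ splits completely.
\item $H$ is the direct product of its images modulo the maximal prime powers dividing $\fn$. Moreover, $|H(\fd)|\ge|\fn|/|\fd|$ and $[H:H(\fd)]\ge|\fd|$.
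\item The genus $g_\fd$ of $L_\fd$ satisfies
\[
2\gamma-\frac5{|\fd|}\ \le\ \frac{2g_\fd-2}{[H:H(\fd)]}\ \le\ 2\gamma .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Fb$ be the algebraic closure of $\F_q$. Tensor products are over $\F_s$. For an $\F_s$-algebra $E$, let $\sigma$ act on $E\otimes\cS$ by $x\otimes y\mapsto x^s\otimes y$. The \emph{coordinates} of an element of $E\otimes\cS$ are taken in a fixed $\F_s$-basis of $\cS$. We use Lang's theorem \cite{Lan} in this form: if $E$ is a separably closed field, $i\ge1$, and $Z_0\in\GL_l(E\otimes\cS)$, then $\sigma^iZ=Z_0Z$ for some $Z\in\GL_l(E\otimes\cS)$.

\medskip\noindent\emph{The equation.}
Choose a unit $\xi\in\Fb\otimes\cS$ with $\sigma^r\xi=T\xi$, and put $\kappa=\sigma\xi/\xi$. Then $\kappa$ is a unit of $\F_q\otimes\cS$, and $\prod_{i=0}^{r-1}\sigma^i\kappa=T$. Consider the equation
\begin{equation}\label{eq:drinfeld}
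\sigma^rf+\kappa u\,\sigma^kf=f,\qquad f\in\F_q(u)^{\rm sep}\otimes\cS .
\end{equation}
Write it as a first-order system for $(f,\sigma f,\dots,\sigma^{r-1}f)$. Lang's theorem shows that the solutions form a free $\cS$-module $V$ of rank $r$, and that $V/\fd V$ is the module of solutions of the same equation modulo $\fd$. Let $L$ be generated by the coordinates of all solutions. Then $H\subseteq\GL(V)$, and $L_\fd$ is the field constructed in the same way modulo $\fd$.

In coordinates, \eqref{eq:drinfeld} reads $f_i^q+u\sum_l\kappa_{il}f_l^{s^k}=f_i$ with $\kappa_{il}\in\F_q$. This system is monic and has constant invertible Jacobian, so it defines a finite \'etale cover of the affine $u$-line. At $u=0$ it becomes $f_i^q=f_i$, and all its solutions are rational. This proves part 1. In particular, the constant field of $L$ is $\F_q$, and we may extend constants to $\Fb$ without changing $H$ or the genus.

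\medskip\noindent\emph{Solving the equation at infinity.}
Put
\[
e=(s^j-1)(s^k-1),\qquad a=s^j-1,\qquad b=s^r-1 .
\]
Let $K_\infty=\Fb((1/u))$ and $K'=\Fb((\pi))$, where $\pi^e=1/u$, and let $\fo=\Fb[[\pi]]\otimes\cS$. The substitution $f=\pi^aF$ turns~\eqref{eq:drinfeld} into $\cD F=0$, where
\[
\cD=\pi^{ab}\sigma^r+\kappa\sigma^k-1 .
\]
Hensel's lemma applies to any operator $\sum a_i\sigma^i$ over $\fo$ in which $a_0$ is a unit, since the derivative of $\sigma$ is zero.

Choose a unit $\alpha\in\Fb\otimes\cS$ with $\sigma^k\alpha=\kappa^{-1}\alpha$, and a basis $\beta_1,\dots,\beta_k$ of $\F_{s^k}$ over $\F_s$. The elements $\alpha\beta_l$ lift to solutions $F_1,\dots,F_k\in\fo$ of $\cD F=0$. The matrix $(\sigma^iF_l)_{0\le i<k,\,1\le l\le k}$ is invertible over $\fo$, because modulo $\pi$ it is a Moore matrix with rows multiplied by units. Hence there is a unique monic operator $\cD_1$ of order $k$ over $\fo$ that kills all $F_l$. Dividing on the right, we get $\cD=\cD_2\cD_1$, since the remainder has order less than $k$ and kills all $F_l$.

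Write $\cD_2=\sum_{i=0}^ja_i\sigma^i$. Then $a_j=\pi^{ab}$. Reducing the division modulo $\pi^{ab}$ shows that $a_0\equiv\kappa$, and $a_i\equiv0$ for $i\ge1$. Consequently $\pi^b\cD_2\pi^{-b}$ has coefficients in $\fo$ and is congruent to $\sigma^j+\kappa$ modulo $\pi$. Choose a unit $\omega\in\Fb\otimes\cS$ with $\sigma^j\omega=-\kappa\omega$, and a basis $\beta'_1,\dots,\beta'_j$ of $\F_{s^j}$ over $\F_s$. We obtain $\Gamma_1,\dots,\Gamma_j\in\fo$ with $\Gamma_h\equiv\omega\beta'_h\pmod\pi$ and $\cD_2(\pi^{-b}\Gamma_h)=0$.

We solve $\cD_1F=\pi^{-b}\Gamma_h$ by variation of constants. Define $c_1,\dots,c_k\in\fo$ by requiring $\sum_l(\sigma^iF_l)c_l$ to be $0$ for $1\le i<k$ and $1$ for $i=k$. Modulo $\pi$ we have $c_l\equiv\beta_l^*/\sigma^k\alpha$, where $(\beta^*_l)$ is the basis dual to $(\beta_l)$ under the trace form. Let $y_{lh}\in K'^{\,\rm sep}\otimes\cS$ satisfy
\begin{equation}\label{eq:AS}
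\sigma y_{lh}-y_{lh}=c_l\pi^{-b}\Gamma_h=\pi^{-b}\big(\beta_l^*\beta_h'\,\eta+O(\pi)\big),\qquad\mbox{where }\eta=\omega/\sigma^k\alpha .
\end{equation}
Put $F'_h=\sum_lF_ly_{lh}$. By induction, $\sigma^iF'_h=\sum_l(\sigma^iF_l)y_{lh}$ for $i<k$, and for $i=k$ there is an additional term $\pi^{-b}\Gamma_h$. So $\cD_1F'_h=\pi^{-b}\Gamma_h$. The $r$ solutions $F_l,F'_h$ are independent over $\cS$, as one sees by applying $\cD_1$, and so they form a basis. The formulas for $\sigma^iF_h'$ also show that the field $L'$ generated over $K'$ by all solutions is generated by the coordinates of the $y_{lh}$.

\medskip\noindent\emph{The wild inertia group.}
From the equations for $\alpha$ and $\omega$,
\[
\frac{\sigma^{jk}\eta}{\eta}=(-1)^k\prod_{i=0}^{k-1}\sigma^{ij}\kappa\cdot\prod_{i=1}^{j}\sigma^{ik}\kappa=(-1)^kT .
\]
The last equality holds because $j\equiv-k\pmod r$ and $\gcd(k,r)=1$, so that the exponents run over all residues modulo $r$.

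It follows that the coordinates of $\eta$ are linearly independent over $\F_{s^{jk}}$. Indeed, let $\lambda:\cS\to\F_{s^{jk}}$ be $\F_s$-linear, extend it $\Fb$-linearly, and suppose $\lambda(\eta)=0$. Raising repeatedly to the power $s^{jk}$ gives $\lambda(T^i\eta)=0$ for all $i$. Since $\eta$ is a unit, the $T^i\eta$ span $\Fb\otimes\cS$, so $\lambda=0$.

The products $\beta_l^*\beta'_h$ form a basis of $\F_{s^{jk}}$ over $\F_s$, since $j$ and $k$ are coprime. So, by~\eqref{eq:AS}, for every nontrivial $\F_s$-linear combination $y$ of the coordinates of the $y_{lh}$, the series $y^s-y\in K'$ has a pole of order exactly $b$. This order is prime to $p$. By Artin--Schreier theory, $\mathrm{Gal}(L'/K')$ is the group of all translations of $(y_{lh})$ by $\cS^{k\times j}$, and each of its nontrivial characters has conductor $b+1$. As $K'/K_\infty$ is tame, this group is the wild inertia group $I\subseteq H$. In our basis,
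\[
I=\left\{\begin{pmatrix}1&o\\0&1\end{pmatrix}:\ o\in\cS^{k\times j}\right\}.
\]

The fixed field of the normal closure of $I$ is a cover of the projective line that is ramified only at infinity, and tamely there. By the Hurwitz formula it is trivial. So $H$ is generated by conjugates of $I$. Now $\GL_r(\cS)$ is a direct product over the prime factors of $\fn$, and $I$ is the product of its intersections with the factors. Hence the same holds for $H$. The two inequalities in part 2 already hold within $I$.

\medskip\noindent\emph{The genus.}
It suffices to treat $\fd=\fn$. Normalize the valuation so that $1/u$ has value $1$, and let $Q=|I|\ge|\fn|$. By the conductor-discriminant formula, the different of $L'/K_\infty$ has valuation
\[
\frac{e-1}e+\frac{b+1}e\Big(1-\frac1Q\Big)=2+2\gamma-\frac{b+1}{eQ},
\]
where we used $b/e=1+2\gamma$. The extension $L'/LK_\infty$ is tame, and $LK_\infty/K_\infty$ has ramification index at least $Q$. So the valuation of the different of $L'/LK_\infty$ lies between $0$ and $1/Q$. Since $(b+1)/e\le4$, the different of $LK_\infty/K_\infty$ has valuation between $2+2\gamma-5/Q$ and $2+2\gamma$. Part 3 follows from the Hurwitz formula.
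\end{proof}

\subsection{The Codes}

Let $m$ be a large integer. Let $d=O(\log m)$ be the least degree in which $\F_s[T]$ has at least $m$ monic irreducible polynomials. Take $t=\lfloor m/d\rfloor$ of them, $\fp_1,\dots,\fp_t$, and let $\fp$ be their product. Then $m/2\le\deg\fp\le m$.

Apply Proposition~\ref{prop:curves} with $\fn=\fp^m$. Let $X$, $Y_i$ and $Y$ be the curves corresponding to the divisors $\fp$, $\fp\fp_i^{m-1}$ and $\fp^m$, and put $K=\F_q(X)$. The cover $Y\to X$ has Galois group
\[
G=H(\fp)=G_1\times\dots\times G_t,
\]
where $G_i$ is the group of $Y_i\to X$. The subgroups $G^{(c)}=H(\fp^c)$, $1\le c\le m$, satisfy~\eqref{eq:series} with $\nu=O(m)$. So we are in the setting of Section~\ref{sec:pgroup}, with
\begin{equation}\label{eq:sizes}
M=\log_p|G|=\Theta(m^2),\qquad \log|G_i|=O(m\log m).
\end{equation}
The curve $X$ has $N_0=[H:G]$ rational places above $u=0$. They split completely in $Y$, and
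\begin{equation}\label{eq:base}
s^{m/2}\le N_0\le s^{r^2m},\qquad g_X\le\gamma N_0+1 .
\end{equation}
Set aside $t$ of these places, $Q_1,\dots,Q_t$. Let $\cP$ be the set of the other $N=N_0-t$.

For each place $P$ of $X$ above $u=0$, choose a place of $Y$ above it. This gives an embedding $F\mapsto F_P$ of $\F_q(Y)$ into the completion $K_P$. The map
\[
\iota_P:\F_q(Y)\to K_P[G],\qquad \iota_P(F)=\sum_{\tau\in G}(\tau^{-1}F)_P\cdot\tau,
\]
is a homomorphism of left $K[G]$-modules. Its coefficients are the expansions of $F$ at the $|G|$ places above $P$. For $\theta_i\in\F_q(Y_i)$, let $\Theta_{i,P}\in K_P[G_i]$ be the analogous sum over $G_i$. Its augmentation is the trace of $\theta_i$ to $K$. The $\Theta_{i,P}$ for different $i$ commute, and
\begin{equation}\label{eq:product}
\iota_P(\theta_1\cdots\theta_t)=\Theta_{1,P}\cdots\Theta_{t,P}.
\end{equation}

\begin{lemma}\label{lem:theta}
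For each $i$ there are an effective divisor $\rho_i$ on $X$, supported above $u=\infty$ and of degree at most $5N_0s^{-m/2}$, and a function $\theta_i\in\F_q(Y_i)$ of trace $1$, whose poles are bounded by the pullback of $\rho_i+2g_XQ_i$.
\end{lemma}

\begin{proof}
For a place $P$ of $X$, let $e_P$ and $d_P$ be the ramification index and the different exponent in $Y_i$. Put $\rho_i=\sum_P\lfloor d_P/e_P\rfloor P$. By the Hurwitz formula and part 3 of Proposition~\ref{prop:curves},
\[
\deg\rho_i\ \le\ \frac{2g_{Y_i}-2}{|G_i|}-(2g_X-2)\ \le\ \frac{5N_0}{|\fp|}.
\]
Let $\mathcal O\subset K$ be the ring of functions regular outside $Q_i$. The trace maps the integral closure of $\mathcal O$ in $\F_q(Y_i)$ onto the ideal $\prod P^{\lfloor d_P/e_P\rfloor}$ \cite[Chapter III, \S3]{Ser}. So there is a function $\theta$ of trace $1$ whose poles are bounded by the pullback of $\rho_i$, except above $Q_i$.

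It remains to reduce the poles above $Q_i$. Let $\Theta\in K_{Q_i}[G_i]$ be the expansion of $\theta$, and let $\mathfrak a$ be the augmentation ideal of $\F_q[G_i]$. Suppose that $\Theta=\Theta'+\Theta''$, where $\Theta'$ has a pole of order at most $2g_X$, and $\Theta''\in K_{Q_i}\otimes_{\F_q}\mathfrak a^c$. This holds for $c=1$, with $\Theta'=1$. The divisor $2g_XQ_i$ is nonspecial, so there is $\chi\in\mathcal O\otimes_{\F_q}\mathfrak a^c$ such that $\Theta''+\chi$ has a pole of order at most $2g_X$. Replace $\theta$ by $(1+\chi)\theta$. This preserves the trace and the bound on the other poles. The new expansion is
\[
\Theta'+(\Theta''+\chi)+\chi(\Theta-1),
\]
and its last term lies in $K_{Q_i}\otimes_{\F_q}\mathfrak a^{c+1}$. Since $\mathfrak a$ is nilpotent, the process terminates.
\end{proof}

Fix these functions and put $\theta=\theta_1\cdots\theta_t$. Choose a divisor $D$ on $X$ of degree $\lfloor RN\rfloor+g_X$ whose support avoids the places above $u=0$. Let $\cH$ be the space of all $\phi\in K[G]$ such that
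\begin{enumerate}
\item[(a)] outside $Q_1,\dots,Q_t$, the poles of the coefficients of $\phi$ are bounded by $D$;
\item[(b)] for each $i$, the product $\phi\,\Theta_{i,Q_i}$ has no pole at $Q_i$.
\end{enumerate}
Let $C$ consist of the vectors of values of the functions $\phi\theta$, $\phi\in\cH$, at the $n=N|G|$ places of $Y$ above $\cP$. By~\eqref{eq:product}, the codeword of $\phi$ is $x=(x_P)_{P\in\cP}\in\Lambda^N$, where
\begin{equation}\label{eq:word}
x_P=\phi(P)\,\Theta_{1,P}(P)\cdots\Theta_{t,P}(P).
\end{equation}
Note that $\log n=\Theta(m^2)$.

\begin{lemma}\label{lem:params}
$C$ is a subcode of an AG code on $Y$. Its rate is at least $R$, and its relative distance is at least $1-\gamma-R-o(1)$.
\end{lemma}

\begin{proof}
Each $\Theta_{i,P}$ has augmentation $1$ and is therefore invertible. So $\phi\theta\ne0$ for $\phi\neq0$. By (b) and~\eqref{eq:product}, $\phi\theta$ has no pole above $Q_i$, since the factors $\Theta_{i',Q_i}$ with $i'\ne i$ have none. By (a), the poles of $\phi\theta$ are bounded by the pullback of $D+\sum\rho_i$. Hence it vanishes at no more than $|G|(\deg D+\sum\deg\rho_i)$ of the $n$ places. By~\eqref{eq:base} and Lemma~\ref{lem:theta}, this number is at most $(R+\gamma+o(1))n$. This gives the distance, and shows that $\dim C=\dim\cH$ for large $m$.

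Conditions (a) and (b) define a vector bundle of rank $|G|$ on $X$, whose space of global sections is $\cH$. Since $\Theta_{i,Q_i}\equiv1$ modulo $J_1$, the ideals $J_c$ filter this bundle, and the successive quotients are direct sums of copies of the line bundle of $D$. The Euler characteristic is additive, so
\[
\dim\cH\ \ge\ |G|(\deg D+1-g_X)\ \ge\ Rn. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:system}
For large $m$, the code $C$ has the form required in Proposition~\ref{prop:elim}, with $w_0=\max_i|G_i|$ and $U,E=O(m^4N)$.
\end{lemma}

\begin{proof}
The inverse of $\Theta_{i,Q_i}$ is $\sum_{c=0}^{pmM}(1-\Theta_{i,Q_i})^c$, so its pole has order at most $\beta=2g_X\cdot pmM=O(m^3N)$. By (b), the coefficients of every $\phi\in\cH$ lie in $\cL(D+\beta\sum Q_i)$. Fix a basis $(f_l)$ of this space and write $\phi=\sum_lf_lz_l$ with $z_l\in\Lambda$.

The unknowns of the system are the $z_l$ and elements $v_{P,i}\in\Lambda$, for $P\in\cP$ and $0<i<t$. Write $v_{P,0}$ for $\sum_lf_l(P)z_l$ and $v_{P,t}$ for $x_P$. The equations are of two kinds.
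\begin{itemize}
\item For each $i$, the Laurent coefficients of $\phi\,\Theta_{i,Q_i}$ at $Q_i$ of orders $-1,\dots,-(\beta+2g_X)$ vanish.
\item For each $P\in\cP$ and $1\le i\le t$, we have $v_{P,i}=v_{P,i-1}\Theta_{i,P}(P)$.
\end{itemize}
By (b) and~\eqref{eq:word}, the system is solvable exactly when $x\in C$. In every equation the variables are multiplied on the right by elements of a single subalgebra $\F_q[G_i]$, which gives the value of $w_0$. The numbers of unknowns and equations are $O(t(\beta+N))=O(m^4N)$.

Finally, set $x=0$ and reduce the system modulo $J_1$. Every $\Theta_{i,P}$ becomes $1$, and $\phi$ becomes a scalar function. The first kind of equation says that $\phi\in\cL(D)$. The second says that $\phi(P)=v_{P,1}=\dots=v_{P,t-1}=0$ for all $P\in\cP$. As $\deg D<N$, all unknowns vanish. Thus $\overline A$ has rank $U$.
\end{proof}

We can now apply Proposition~\ref{prop:elim} with $\epsilon=m^{-7}$. The number of added coordinates is
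\[
O(m^{-7}\cdot m^2\cdot m^4N|G|)=O(n/m)=O(n/\sqrt{\log n}).
\]
We have $W=O(m^2\sqrt{\log m})$ and $\nu=O(m)$. So, by~\eqref{eq:sizes} and~\eqref{eq:base},
\[
\log w=O\Big(m\log m+m^{3/2}(\log m)^{1/4}+m(\log m)^{3/2}\Big)=O\Big((\log n)^{3/4}(\log\log n)^{1/4}\Big).
\]
Together with Lemma~\ref{lem:params}, this proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:kummer}}\label{sec:kummer}

Here we use an abelian cover of degree prime to $p$. The code then splits into short codes after a Kronecker change of basis, and Lemma~\ref{lem:kron} alone suffices. As in \cite{CG}, the many split places come from a subfield.

Let $\ell$ be a prime dividing $(q-1)/(s-1)$. Then $\F_q$ contains the $\ell$-th roots of unity, and every element of $\F_s^*$ is an $\ell$-th power in $\F_q$. Take a sequence of curves $X$ over $\F_s$ with $N_0\to\infty$ rational places and $N_0/g_X\to A(s)$. Put $M=\lfloor\sqrt{N_0}\rfloor$. Let $\mathcal B$ be a set of $M+1$ rational places, and let $\cP$ be the set of the other $N$.

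The principal divisors supported on $\mathcal B$ form a free abelian group of rank $M$, since the class group is finite. This group does not change when the constants are extended to $\F_q$. Let $f_1,\dots,f_M\in\F_s(X)$ be functions whose divisors form a basis of it. If $f^a=\prod f_i^{a_i}$ is an $\ell$-th power in $\F_q(X)$, then the divisor of its $\ell$-th root is supported on $\mathcal B$, so $\ell$ divides every $a_i$. Hence the equations
\[
y_i^\ell=f_i,\qquad i=1,\dots,M,
\]
define a cover $Y\to X$ of degree $\ell^M$ over $\F_q$. Every $P\in\cP$ splits completely in $Y$, because $f_i(P)\in\F_s^*$.

Fix $0<R<1-1/A(s)$. From now on we work over $\F_q$. Let $D$ be a divisor on $X$ of degree $\lfloor RN\rfloor+g_X+M+1$ whose support avoids $\cP$. For $a\in\{0,\dots,\ell-1\}^M$ put
\[
D_a=D+\big\lfloor\mathrm{div}(f^a)/\ell\big\rfloor,
\]
where each coefficient is rounded down. Then $\deg D_a\ge\deg D-M-1$, so $\dim\cL(D_a)\ge RN$. Let $C$ be obtained by evaluating the functions
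\[
F=\sum_a\phi_a\,y^a,\qquad\phi_a\in\cL(D_a),
\]
at the $n=N\ell^M$ places above $\cP$. The poles of $F$ are bounded by the pullback of $D$. So $C$ has relative distance at least $1-\deg D/N=1-R-1/A(s)-o(1)$, and rate at least $R$.

Let $V_{i,P}$ be the Vandermonde matrix of the $\ell$ distinct $\ell$-th roots of $f_i(P)$, and let $V_P=V_{1,P}\otimes\dots\otimes V_{M,P}$. The values of $F$ above $P$ form the vector $V_P\,(\phi_a(P))_a$. Thus $C$ is the kernel of the following map: first apply $V_P^{-1}$ above each $P$, and then, for each $a$, apply a parity-check matrix of the code $\{(\phi(P))_{P\in\cP}:\phi\in\cL(D_a)\}$.

The second step is an $N$-sparse matrix. For the first step, each $V_{i,P}$ has nonzero leading principal minors, so it is a product of a lower and an upper triangular matrix. Hence $V_P^{-1}$ is a composition of two maps covered by Lemma~\ref{lem:kron}. Take $\epsilon=M^{-2}$. We obtain a $w$-sparse lengthening of $C$ by at most $2n/M$ coordinates, where
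\[
\log w=O\big(\log N+\sqrt M(\log M)^{3/2}\big).
\]
Since $N=O(M^2)$ and $\log n=\Theta(M)$, the theorem follows. \qed

\section{Comparison to Other Bounds}\label{sec:compare}

\subsection{The Gilbert--Varshamov Bound}

The maximum of $H_q(\delta)-\delta$ is $\log_q(2-1/q)$, and it is attained at $\delta=(q-1)/(2q-1)$. So the line $1-\delta-\gamma$ passes above the GV curve exactly when
\[
\gamma<\log_q(2-1/q).
\]
For squares take $j=k=1$. For other non-prime $q$ take $s=p$ and $k=j+1$. The inequality then holds for all non-prime $q\ge49$ except $125$ \cite{BBGS}, which gives the last claim of Corollary~\ref{cor:main}. For example, for $q=49$ and $\delta=48/97$, the GV bound gives rate $0.3296\ldots$, while our sparse codes have rate $0.3384\ldots$.

When $q$ is a fourth power, Theorem~\ref{thm:kummer} gives the rate $1-\delta-1/(q^{1/4}-1)$. This line passes above the GV curve for $q\ge19^4$.

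\subsection{Other Codes with Low-Weight Checks}

For fixed $\delta$, the GV bound comes within $\epsilon$ of the Singleton bound $1-\delta$ only when $q=2^{\Omega(1/\epsilon)}$. The expander-based constructions of \cite{AEL,GI} also use alphabets at least exponential in $1/\epsilon$. Corollary~\ref{cor:main} gives sparse codes with this gap over fields of size $O(1/\epsilon^2)$. Those earlier constructions have advantages that we do not claim for ours, notably linear-time decoding.

Locally recoverable codes on curves \cite{BTV} have some checks of low weight, but these are not required to span the dual code. In our codes the sparse checks define the code.

The added coordinates can also be removed. Keep only the codewords that vanish on them, and delete the corresponding columns of the parity-check matrix. This shows that the code $C$ of Theorem~\ref{thm:main} contains a $w$-sparse subcode of codimension $o(n)$.

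\subsection{Bounded Weight}

The upper bounds of \cite{BKLM,BL,IS,SY,AG} concern fixed $w$, and our method does not reach that regime. Both proofs keep a window of degrees that contains almost all monomials in $\Theta(\log n)$ variables. Such a window has width $\Omega(\sqrt{\log n})$, and the weight of the checks grows with this width. It remains open whether, for some $q$, some $\delta$ and some constant $w$, one has $R_{q,w}(\delta)>1-H_q(\delta)$.

\end{document}
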